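\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\XX{\mathcal X}\def\CC{\mathcal C}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{A computable bound on the ribbon predecessors of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a knot $J$ is ribbon concordant, or only strongly homotopy-ribbon concordant, to a knot $K$, then the crossing number of $J$ is bounded by a computable function of the crossing number of $K$. Neither knot is assumed to be fibered or hyperbolic. This is an effective form of the conjecture of Baldwin and Sivek that a knot has finitely many predecessors. As a corollary, the length of any chain of ribbon concordances below $K$ is computably bounded.
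\end{abstract}
\maketitle

\section{Introduction}

A smooth concordance in $S^3\times[0,1]$ from a knot $J$ to a knot $K$ is \emph{ribbon} if it has no local maxima. It is \emph{strongly homotopy-ribbon} if its exterior can be built from the exterior of $J$ using $1$- and $2$-handles only. The first condition implies the second \cite{Go}. We write $J\le K$, and call $J$ a \emph{predecessor} of $K$, when a concordance of the second kind exists.

Since Gordon's work \cite{Go}, the guiding principle of the subject has been that $J$ should be simpler than $K$. Ribbon concordances induce injections on knot Floer homology \cite{Ze} and on Khovanov homology \cite{LZ}. Miller and Zemke \cite{MZ} and Gujral and Levine \cite{GL} extended these results to the strongly homotopy-ribbon case, and Agol \cite{Ag22} proved that ribbon concordance is a partial order. None of this bounds the size of a diagram of $J$, because infinitely many knots can share both homologies \cite{HeW}. Our main theorem supplies such a bound.

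\begin{theorem}\label{main}
There is an algorithm which, given a diagram of a knot $K$, produces a finite list of knots containing every $J\le K$. Equivalently, there is a computable function $f$ such that the crossing numbers satisfy $c(J)\le f(c(K))$ whenever $J\le K$.
\end{theorem}

\begin{corollary}\label{cor}
Every knot $K$ has finitely many predecessors. The length of any chain $K\ge K_1\ge K_2\ge\cdots$ of distinct knots is bounded by a computable function of $c(K)$.
\end{corollary}

Finiteness was proposed by Baldwin and Sivek \cite{BS}, \cite[Conjecture 1.1]{BHS}, and the termination of chains is a question of Gordon \cite[Question 6.2]{Go}. The closest earlier results concern fibered knots. Baldwin, Hanselman and Sivek \cite{BS,BHS} showed that every knot has finitely many \emph{fibered} predecessors. They bounded the volumes of these, and suggested that their argument could be made algorithmic. Agol and Ren \cite{AR} proved finiteness, with an algorithm, when $K$ is fibered. These arguments all use the monodromy of $J$.

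\subsection{Three estimates}

As in Agol and Liu's work on epimorphisms of knot groups \cite{AL}, we first bound the volume and then control Dehn fillings. Let $\vol(J)$ be the total volume of the hyperbolic pieces of the exterior of $J$.

\begin{theorem}\label{volume}
From $K$ one can compute an upper bound for $\vol(J)$, valid for all $J\le K$.
\end{theorem}

The proof compares $L^2$-torsions. It needs a quotient of the fundamental group of the concordance exterior which is sofic, contains the group of $J$, and makes the cobordism $L^2$-acyclic. We obtain one from Theorem \ref{unwind}, which says that no essential loop in a knot exterior lifts to an infinite tower of compact pieces of free abelian covers. Such towers come from the work of Howie \cite{Ho}. The linear statement that knot groups are Lewin is due to S\'anchez-Peralta \cite{SP}.

After this, each hyperbolic piece is a filling of one of finitely many manifolds. The second estimate is the rank inequality for knot Floer homology. It confines the filling slopes and gluing maps to finitely many families of Dehn twists. Here we use Gabai's idea of a hierarchy that avoids a torus \cite{Ga87}, and a normal surface argument modeled on Lackenby's \cite{La}. Floer homology can be blind to twisting \cite{HeW}. The third estimate, on Cheeger--Gromov $\rho$-invariants, bounds the number of twists.

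\begin{remark}
We do not estimate the growth of $f$. The algorithm does not decide which knots on its list really are predecessors. The proof uses the handle decomposition, so it does not apply to concordances that are only homotopy-ribbon in the sense of \cite{MZ}.
\end{remark}

\subsection*{Organization}
Section \ref{prelim} collects background. Section \ref{towers} proves the theorem on towers, and Section \ref{secvol} deduces Theorem \ref{volume}. Section \ref{templates} sets up the gluing problem, which is studied with Floer homology in Section \ref{floer} and with $\rho$-invariants in Section \ref{twist}. Theorem \ref{main} is proved in Section \ref{final}.

\section{Preliminaries}\label{prelim}

\subsection{Knots and concordances}
Let $X_K$ be the exterior of $K$. If $J\le K$, the exterior $W$ of the concordance is a homology cobordism. It is obtained from $X_J$ by adding equally many $1$- and $2$-handles, and from $X_K$ by adding $2$- and $3$-handles. In particular $\pi_1X_K\to\pi_1W$ is onto.

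Put $d(K)=\dim_{\mathbb F_2}\widehat{HFK}(K)$. This number is computable, is multiplicative under connected sum, and is at least $3$ for nontrivial knots. It bounds the sum of the absolute values of the coefficients of $\Delta_K$. By \cite{MZ},
\begin{equation}\label{rank}
J\le K\quad\Longrightarrow\quad d(J)\le d(K).
\end{equation}

Each JSJ torus of $X_J$ bounds the exterior of a nontrivial knot. We call these knots, and $J$ itself, the \emph{companions} of $J$. The \emph{root} of a nontrivial knot $C$ is the JSJ piece containing $\partial X_C$. It is a torus knot exterior, a cable space, a composing space, or hyperbolic. Its other boundary tori bound the exteriors of the \emph{children} of $C$. See \cite{Bu}.

\subsection{Sutured manifolds}
We follow \cite{Ga83,Ju10}. In particular, a decomposing surface has no boundary curve that bounds a disk in $R_\pm$, and it meets each toroidal suture in coherently oriented curves. We write $N|S$ for the result of decomposing $N$ along $S$, and $\rk N=\dim SFH(N)$. If $E$ has torus boundary, $(E,\beta)$ denotes $E$ with two sutures of slope $\beta$. Thus $d(K)=\rk(X_K,\mu)$.

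A sutured manifold is \emph{reduced} if every incompressible product annulus is parallel to a suture. It is \emph{horizontally prime} if every horizontal surface is parallel to $R_+$ or $R_-$. A taut manifold becomes reduced after decomposing along a suitable family of incompressible product annuli. We use the following facts.

\begin{itemize}
\item[(S1)] If $N$ is taut and $0\ne u\in H^1(N;\Z)$, then $u$ is dual to a groomed surface $S$ with $N|S$ taut \cite[Lemma 0.7]{Ga87}. Any union of components of $S$ also gives a taut decomposition. So do product disks and incompressible product annuli \cite[Lemmas 3.5, 3.12]{Ga83}.
\item[(S2)] If $N$ is balanced and $S$ is nice, then $\rk(N|S)\le\rk N$. For surfaces without closed components, niceness is a condition on $\partial S$, and groomed and horizontal surfaces satisfy it. A taut balanced $N$ has $\rk N\ge1$. If also $H_2(N)=0$, then equality holds only for products \cite{Ju08,Ju10}.
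\item[(S3)] Suppose $N$ is taut, balanced, reduced and horizontally prime, with $H_2(N)=0$. If $S$ is nice and $[S]\neq0$ in $H_2(N,\partial N)$, then $\rk(N|S)<\rk N$. Indeed, $SFH(N|S)$ is the part of $SFH(N)$ supported on a hyperplane, while the support of $SFH(N)$ has full dimension \cite{Ju10}.
\item[(S4)] Let $N$ be taut. Let $\widehat N$ be a balanced manifold with $H_2(\widehat N)=0$, obtained by gluing solid tori or knot exteriors to the toroidal sutures of $N$, if there are any. Decomposing along a product disk or an incompressible product annulus in $N$ does not increase $\rk\widehat N$.
\end{itemize}
For disks, and for annuli with a boundary curve that is nonzero in $H_1(R_\pm)$, (S4) is in \cite{Ju08,Ju10}. Otherwise the annulus $A$ cuts off subsurfaces $F_\pm\subset R_\pm$, which have the same positive genus by tautness. Decompose first along the horizontal surface $(R_-\smallsetminus F_-)\cup A\cup F_+$. The result differs from $\widehat N|A$ by product pieces, and the preceding cases remove these.

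A connected submanifold of $S^3$ with connected complement has connected boundary and $H_2=0$. The same is then true of the pieces obtained by cutting it along a surface with no closed components.

\section{Towers over a knot exterior}\label{towers}

Fix a knot exterior $X$. In this section every CW complex comes with a map to $X$, and all maps and gluings respect these.

\begin{definition}
A loop $\gamma$ in a complex $Z$ is \emph{buried} if there is a sequence $Z\leftarrow K_0\leftarrow K_1\leftarrow\cdots$ of finite connected complexes with two properties. Each map $K_{i+1}\to K_i$ is zero on $H_1(\,\cdot\,;\Q)$. Also, up to free homotopy, $\gamma$ lifts compatibly to every $K_i$. We say that $Z$ \emph{unwinds} if every buried loop in $Z$ is null-homotopic in $X$.
\end{definition}

\begin{theorem}\label{unwind}
The knot exterior $X$ unwinds.
\end{theorem}

\begin{lemma}\label{basic}
A complex $Z$ unwinds in each of the following cases:
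\begin{enumerate}
\item it maps to a complex that unwinds;
\item all its finite subcomplexes unwind;
\item some regular $\Z^b$-cover of it unwinds;
\item it is obtained by attaching $1$-cells to a complex $Y$ that unwinds.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are immediate. Part (3) holds because $K_1$ lifts to the cover.

For (4), let $\gamma$ be a buried edge loop. By lifting the $K_i$ in turn, we find finite connected complexes $Z_0\subset Z$ and $Z_1,Z_2,\dots$, all containing lifts of $\gamma$, with $Z_{i+1}$ a subcomplex of the maximal free abelian cover of $Z_i$. Let $Y_i\subset Z_i$ be the preimage of $Y$. Since $H_1(Y_i)$ injects into $H_1(Z_i)$, each map $Y_{i+1}\to Y_i$ is zero on rational $H_1$.

Let $\Gamma_i\subset Z_i$ be the graph traced by the lift of $\gamma$. These graphs have bounded size, so the surjections $\Gamma_{i+1}\to\Gamma_i$ are isomorphisms for large $i$. Every loop in such a $\Gamma_i$ is then rationally null-homologous in $Z_i$. Hence each edge of $\Gamma_i$ outside $Y_i$ separates $\Gamma_i$. It follows that $\gamma$ is a product of conjugates of loops in $\Gamma_i\cap Y_i$, and these are buried in $Y$.
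\end{proof}

A \emph{block} is a connected, $\pi_1$-injective, taut sutured submanifold $M\subset X$ with connected boundary and at least one suture, all sutures being annular. Given a map $R_-(M)\to Y$, we write $Y\cup M$ for the result of gluing along it.

\begin{proposition}\label{block}
If $Y$ unwinds and $M$ is a block, then $Y\cup M$ unwinds.
\end{proposition}

\begin{proof}
We induct on $\rk M$. Products cause no difficulty. Decomposing $M$ along incompressible product annuli does not change the homotopy type of $Y\cup M$, and the pieces can be attached one at a time. By (S4), we may therefore assume that $M$ is reduced. A horizontal surface not parallel to $R_\pm$ cuts $M$ into blocks of smaller rank, by (S2), and these can be attached from the bottom up. So assume that $M$ is also horizontally prime, and is not a product. Let $R_1,\dots,R_c$ be the components of $R=R_-(M)$. None of them is a disk.

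\smallskip\noindent\emph{Step 1. Suppose $Z$ is obtained from an unwinding complex $Y$ by attaching finitely many copies of $M$. If some $u\in H^1(Z;\Q)$ is nonzero on every copy, then $Z$ unwinds.}

Scale $u$ to be integral. In each copy choose a dual surface $S$ as in (S1), and discard its closed components. By (S3), the components of $M|S$ are blocks of smaller rank. By \cite[Lemma 4.5]{Ju08}, we can isotope $S$, without changing $M|S$, so that no component of $\partial S$ lies entirely in $R$.

In the infinite cyclic cover of $Z$, each copy of $M$ becomes a bi-infinite stack of copies of $M|S$. Start with the preimage of $Y$, and add one lift of $S$ in each stack. Up to homotopy this only attaches $1$-cells, so the result unwinds. Now add the layers above these lifts in order. Each layer meets what precedes it in its negative boundary, so the inductive hypothesis applies. Every finite subcomplex of the cover lies in a complex built in this way, and Lemma \ref{basic} completes the step.

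\smallskip
If $H^1(M,R;\Q)\to H^1(M;\Q)$ is nonzero, then Step 1 proves the proposition. So assume that this map vanishes. Since $\chi(M,R)=0$, we get
\[
\dim H^2(M,R;\Q)=\dim H^1(M,R;\Q)=c-1.
\]
A class on $R$ extends over $M$ exactly when it lies in the kernel of $\delta\colon\bigoplus_aH^1(R_a;\Q)\to H^2(M,R;\Q)\cong\Q^{c-1}$.

\smallskip\noindent\emph{Step 2. If $U_1,\dots,U_c$ are disjoint complexes that unwind, and $R_a$ is glued to $U_a$, then $M\cup U_1\cup\dots\cup U_c$ unwinds.}

For $0\le s\le c$ let $M_s=M\cup U_{s+1}\cup\dots\cup U_c$. An \emph{$s$-array} consists of
\begin{itemize}
\item an unwinding complex $Y$;
\item finite sets $\XX_1,\dots,\XX_s$, with a nonzero class $\phi_x\in H^1(R_a;\Q)$ for each $x\in\XX_a$;
\item a subset $\Xi\subset\XX_1\times\dots\times\XX_s$, and maps $f_{\xi,a}\colon R_a\to Y$ for $\xi\in\Xi$ and $a\le s$.
\end{itemize}
We impose one condition. Let $a\le s$, and let $\kappa\colon\prod_b\XX_b\to\Q$ be independent of the $a$th coordinate. Then there must be a class in $H^1(Y;\Q)$ which, for all $\xi\in\Xi$, pulls back to $\kappa(\xi)\phi_{\xi_a}$ under $f_{\xi,a}$ and to zero under $f_{\xi,b}$ for $b\ne a$. The \emph{total space} of the array is $Y$ with one copy of $M_s$ attached for each $\xi\in\Xi$. We show by downward induction on $s$ that total spaces unwind. The case $s=0$ is Step 2.

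Let $s=c$, and induct on $|\Xi|$. Consider the $(c-1)\times c$ matrices with columns $\delta\phi_{\xi_1},\dots,\delta\phi_{\xi_c}$. Let $r$ be their largest rank for $\xi\in\Xi$. Choose $r$ rows and $r+1$ columns that contain a nonzero $r\times r$ minor for some $\xi^0\in\Xi$. For a chosen column $a$, let $\kappa_a(\xi)$ be the signed minor that omits it. For the other columns put $\kappa_a=0$. Then $\kappa_a$ is independent of $\xi_a$. Since all minors of size $r+1$ vanish,
\[
\sum_a\kappa_a(\xi)\,\delta\phi_{\xi_a}=0\qquad(\xi\in\Xi).
\]
The sum of the classes on $Y$ associated with the $\kappa_a$ therefore extends over the total space. The extension is nonzero on the copy indexed by $\xi^0$. The union of $Y$ with the copies on which it vanishes unwinds, by induction on $|\Xi|$. Now apply Step 1.

Next let $s<c$, and suppose that the total space of an $s$-array does not unwind. Let $A$ be a complex mapping to $U_{s+1}$, and let $\XX$ be a set of lifts $R_{s+1}\to A$ of the gluing map. Form $Z(A,\XX)$ from $(Y\times\XX)\sqcup(A\times\Xi)$ by attaching a copy of $M_{s+1}$ for each $(\xi,x)\in\Xi\times\XX$. This copy is glued to $Y\times\{x\}$ by the maps $f_{\xi,a}$, and to $A\times\{\xi\}$ by $x$. Our total space is the case $A=U_{s+1}$, with $\XX$ consisting of the gluing map. So by Lemma \ref{basic}, there is a pair $(A,\XX)$ of finite objects, with $A$ connected, for which $Z(A,\XX)$ does not unwind. Shrink $\XX$ until it is minimal with this property. It is nonempty, because $A$ unwinds.

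We claim that every $x\in\XX$ is zero on rational $H_1$. If not, there is $\phi\in H^1(A;\Q)$ for which $\XX'=\{x:x^*\phi\ne0\}$ is nonempty. By minimality,
\[
Y'=Z(A,\XX\smallsetminus\XX')\sqcup(Y\times\XX')
\]
unwinds. We regard $Y'$ as an $(s+1)$-array, with $\XX_{s+1}=\XX'$, $\phi_x=x^*\phi$, and index set $\Xi\times\XX'$. For $a\le s$, the required classes live on $Y\times\XX'$ and come from the given array. For $a=s+1$, take $\kappa(\xi)\phi$ on $A\times\{\xi\}$. This extends by zero over $Y'$, by the definition of $\XX'$. The total space of this array is $Z(A,\XX)$, which contradicts the inductive hypothesis and proves the claim.

So every $x$ lifts to the maximal free abelian cover $\widetilde A$. Let $\widetilde\XX$ be the set of all lifts. Then $Z(\widetilde A,\widetilde\XX)$ is a free abelian cover of $Z(A,\XX)$, so it does not unwind. The same is then true for some finite $A_1\subset\widetilde A$ and $\XX_1\subset\widetilde\XX$. Repeating the argument gives a sequence $A\leftarrow A_1\leftarrow\cdots$ and nonempty finite sets $\XX\leftarrow\XX_1\leftarrow\cdots$. An element of the inverse limit of these sets shows that every loop of $R_{s+1}$ is buried in $U_{s+1}$. This is impossible, since $R_{s+1}$ contains a loop that is essential in $X$.

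\smallskip\noindent\emph{Step 3.} We prove the proposition under the hypothesis that each of $R_1,\dots,R_j$ is glued to a component of $Y$ that meets no other $R_a$. We use downward induction on $j$. The case $j=c$ is Step 2, and the case $j=0$ is the general one.

For $j<c$, consider the infinite cyclic cover of $Y\cup M$ in which the copy $M^i$ is glued to $Y^{i+1}$ along $R_{j+1}$, and to $Y^i$ along the other $R_a$. Build a finite segment of this cover by adding $Y^{i+1}$ and then $M^i$, for increasing $i$. At the moment it is attached, each $M^i$ satisfies the hypothesis for $j+1$. So the segment unwinds, and Lemma \ref{basic} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unwind}]
A minimal genus Seifert surface unwinds by Lemma \ref{basic}(4), and its complement is a block. By Proposition \ref{block}, every finite segment of the infinite cyclic cover of $X$ unwinds.
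\end{proof}

\section{The volume bound}\label{secvol}

Let $\CC$ be the smallest class of groups that contains the trivial group and has the following two properties.
\begin{enumerate}
\item[(i)] If $N\in\CC$ and $G/N\cong\Z$, then $G\in\CC$.
\item[(ii)] If every finite subset of $G$ embeds in a member of $\CC$, preserving the products that lie in the subset, then $G\in\CC$.
\end{enumerate}
This class is closed under subgroups and direct limits. By induction over its definition, it is also closed under finite products.

We use two results of Elek and Szab\'o \cite{ES1,ES2}. First, sofic groups are closed under (i) and (ii). Second, over a sofic group, every matrix with entries in the integral group ring has Fuglede--Kadison determinant at least $1$.

\begin{lemma}\label{inject}
Let $G\in\CC$, and let $A\colon\Z G^k\to\Z G^l$ be a matrix whose augmentation is injective. Then $A$ is injective on $(\ell^2G)^k$.
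\end{lemma}

\begin{proof}
The property passes through (ii) by L\"uck's approximation argument, which applies because of the determinant bound \cite[Chapter 13]{Lu}.

For (i), grade $\ell^2G$ by $G/N$, and suppose that $A$ shifts degrees by at most $e$. The restriction $A_n$ of $A$ to degrees $1,\dots,n$ is a matrix over $\Z N$. Its augmentation is a restriction of the image of $A$ over $\Z[t^{\pm1}]$. That image is injective, since it has a maximal minor that is nonzero at $t=1$. So $A_n$ is injective on $\ell^2$. Let $V=\ker A$, and let $p_n$ be the projection to degrees $1,\dots,n$. Then $A_np_nV$ is supported within $e$ of the two ends of this interval. Hence $n\dim_GV\le\dim_N\overline{p_nV}\le4el$ for all $n$, and $V=0$.
\end{proof}

Let $r(G)$ be the intersection of the kernels of all homomorphisms from $G$ to members of $\CC$. Then $G/r(G)\in\CC$. If $G/N\cong\Z^b$, then $G/r(N)\in\CC$, so $r(G)\subset r(N)$. Since $\CC$ is closed under direct limits, a loop in $r(\pi_1Z)$ lies in $r(\pi_1Z')$ for some finite subcomplex $Z'\subset Z$.

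\begin{lemma}\label{embed}
If $J\le K$, then $\pi_1X_J$ injects into $G=\pi_1W/r(\pi_1W)$.
\end{lemma}

\begin{proof}
Replace $W$ by a complex obtained from $X_J$ by attaching $1$- and $2$-cells. Let $\gamma$ be a loop in $X_J$ that lies in $r(\pi_1W)$. By the preceding remarks, there are finite connected complexes $W_0=W,W_1,\dots$, with $W_{i+1}$ a subcomplex of the maximal free abelian cover of $W_i$, such that $\gamma$ lifts to an element of $r(\pi_1W_i)$.

Let $X_i\subset W_i$ be the preimage of $X_J$. The boundary map $C_2(W_i,X_i)\to C_1(W_i,X_i)$ is injective for $i=0$. Injectivity passes to free abelian covers, by considering a maximal minor, and it clearly passes to subcomplexes. So $H_2(W_i,X_i)=0$, and $H_1(X_i)$ injects into $H_1(W_i)$. Therefore $X_{i+1}\to X_i$ is zero on rational $H_1$. Thus $\gamma$ is buried in $X_J$, and it is trivial by Theorem \ref{unwind}.
\end{proof}

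\begin{proof}[Proof of Theorem \ref{volume}]
Use coefficients in $\ell^2G$, with $G$ as in Lemma \ref{embed}. Write $\tau=\sum_p(-1)^p\log\det\partial_p$, the negative of the $L^2$-torsion. By Lemma \ref{embed} and the theorem of L\"uck and Schick \cite{LS}, $X_J$ is $L^2$-acyclic and $\tau(X_J)=\vol(J)/6\pi$.

The handle complexes of $(W,X_J)$ and $(W,X_K)$ consist of square matrices $A\colon C_2\to C_1$ and $A'\colon C_3\to C_2$ with invertible augmentations. They are $L^2$-acyclic by Lemma \ref{inject}. The sum formula for torsion \cite[Chapter 3]{Lu} gives
\[
\tau(X_J)+\log\det A=\tau(W)=\tau(X_K)-\log\det A'.
\]
All determinants are at least $1$. Hence $\vol(J)/6\pi\le\tau(X_K)\le\log\det\partial_2$, where $\partial_2$ comes from a triangulation of $X_K$. If this triangulation has $n$ triangles, then $\|\partial_2\|\le3n$, and so $\vol(J)\le6\pi n\log3n$.
\end{proof}

\section{Templates and long fillings}\label{templates}

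\begin{lemma}\label{long}
Let $M$ be a compact hyperbolic $3$-manifold with boundary tori $T_0,\dots,T_r$, and let $P_i=\pi_1T_i$. One can compute a finite set $F(M)\subset\bigsqcup_i(P_i\smallsetminus0)$ with the following property. For any subgroups $\Lambda_i\subset P_i$ disjoint from $F(M)$, there is a homomorphism from $\pi_1M$ to a residually finite group whose kernel meets each $P_i$ exactly in $\Lambda_i$.
\end{lemma}

\begin{proof}
Einstein and Groves \cite{EG} construct a cocompact action of $\pi_1M$ on a CAT(0) cube complex, dual to closed quasi-Fuchsian surfaces of Cooper and Futer \cite{CF}. Each $P_i$ is elliptic, and cell stabilizers are finite or parabolic. The hyperplane stabilizers contain no parabolics. So the only nontrivial stabilizers are the conjugates of the $P_i$, and each fixes a single vertex.

The quotient is a finite cubical complex of groups. The flag condition on its developed links is a finite check. An isomorphism of its fundamental group with $\pi_1M$, respecting the $P_i$, has a finite certificate. So we can find such a complex by searching. Let $F(M)$ consist of the nonzero elements of $P_i$ that move some vertex of the link a distance at most $3$, together with a finite set containing those of length at most $2\pi$ on a fixed family of disjoint horocusps.

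Suppose first that the $\Lambda_i$ have finite index. If we replace $P_i$ by $P_i/\Lambda_i$, the links remain flag. The new complex of groups is therefore developable \cite{BH}. So $\bar\pi=\pi_1M/\langle\!\langle\bigcup\Lambda_i\rangle\!\rangle$ contains each $P_i/\Lambda_i$ and acts geometrically on a CAT(0) cube complex. The group $\bar\pi$ is also hyperbolic: the length condition allows the negatively curved coning of \cite{FM}, applied to $\mathbb R^2/\Lambda_i$ equivariantly for $P_i/\Lambda_i$. By Agol's theorem \cite{Ag13}, $\bar\pi$ is residually finite.

In general, $\Lambda_i$ is an intersection of finite index subgroups disjoint from $F(M)$, and we take the product of the resulting homomorphisms.
\end{proof}

\begin{definition}
A \emph{template} is a triangulated manifold $M$ as in Lemma \ref{long}, together with triangulated manifolds $E_1,\dots,E_r$. Each $E_i$ is a solid torus or the exterior of a nontrivial knot. A \emph{gluing} is a choice of homeomorphisms $\varphi_i\colon\partial E_i\to T_i$. Let $\lambda_i$ be the slope that is null-homologous in $E_i$, and put $a_i=\varphi_i(\lambda_i)$. When $E_i$ is a solid torus, we identify $\varphi_i$ with $a_i$.

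A gluing is \emph{geometric} if it produces a knot exterior $X_C$ whose root is hyperbolic and is the union of $M$ with the solid tori, their cores being closed geodesics. In this case let $w_i\in H_1(X_C)=\Z$ be the image of a generator of $H_1(E_i)$. A geometric gluing is \emph{admissible} if $C$ is a companion of some $J\le K$, and $\langle a_i\rangle$ is disjoint from $F(M)$ whenever $E_i$ is a solid torus.
\end{definition}

For an admissible gluing, the meridian $\mu$ of $C$ has a multiple in $F(M)$. Otherwise we could apply Lemma \ref{long} with $\Lambda_0=\langle\mu\rangle$ and $\Lambda_i=\ker(P_i\to\pi_1E_i)$. Amalgamating with the groups $\pi_1E_i$ would then give a nontrivial homomorphism from $\pi_1S^3$. So $\mu$ lies in a computable finite set.

We will also use that the complement of a link of closed geodesics in a hyperbolic manifold is hyperbolic \cite{Ko}.

\section{Consequences of the rank inequality}\label{floer}

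\subsection{Hierarchies that avoid a torus}

\begin{proposition}\label{avoid}
Given a template and an index $i\ge1$, one can compute a finite set $\mathcal B_i$ of slopes on $T_i$ with the following property. For every geometric gluing with $w_i=0$, there is $\beta\in\mathcal B_i$ such that
\[
|a_i\cdot\beta|\le\rk(E_i,\varphi_i^{-1}\beta)\le d(C).
\]
\end{proposition}

The first inequality always holds, because $|a_i\cdot\beta|$ is the absolute value of the Euler characteristic of this sutured Floer group \cite{FJR}. The main point is that $\mathcal B_i$ does not depend on the gluing. This comes from the next lemma.

\begin{lemma}\label{guts}
Let $N^\circ$ be a triangulated sutured manifold with a toroidal suture $T$. One can compute a finite list $\mathcal L$ of sutured manifolds, each containing $T$, with the following property.

Let $N$ be a taut manifold obtained by Dehn filling some, or none, of the other toroidal sutures. Let $S\subset N$ be a decomposing surface, disjoint from $T$ and with no closed components, such that $N|S$ is taut. Then $S$ can be changed to a surface $S^*$ by isotopies, boundary compressions and deletions of boundary-parallel disks, in such a way that:
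\begin{enumerate}
\item up to product balls, $N|S^*$ is obtained from $N|S$ by decomposing along product disks;
\item after decomposing $N|S^*$ along some incompressible product annuli, and drilling out the cores that miss $S^*$, the component containing $T$ lies in $\mathcal L$, up to a homeomorphism fixing $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink the annular sutures to curves, and subdivide so that each edge meets them at most once. Below, ``bounded'' means bounded by a number computable from this triangulation.

Among decomposing surfaces obtained by the stated moves and satisfying (1), choose $S^*$ to minimize first the number of meridian disks in the solid tori, and then the number of intersections with edges. We claim that $S^*\cap N^\circ$ can be taken to be normal. Since $S^*$ is incompressible, the usual normalization moves are isotopies, with one possible exception. This is a disk $D$ whose boundary consists of an arc in $S^*$ and an arc $b$ in an edge of $\partial N$ outside the toroidal sutures. Suppose that $D$ lies on the side of $S^*$ that becomes part of $R_+$; the other case is symmetric.

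If $b\subset R_+$, then by tautness $\partial D$ bounds a disk in $R_+(N|S^*)$. This disk consists of one bigon in $S^*$ and one in $R_+$, so an isotopy reduces the complexity. Otherwise $D$ is a product disk in $N|S^*$. Compressing $S^*$ along $D$ reduces the complexity, and changes $N|S^*$ by decomposition along $D$. If this creates a boundary curve bounding a disk in $R_-$, then that disk is the negative boundary of a product ball. The positive boundary of the ball is a disk component of the surface, which we delete. This proves the claim.

Call a piece of a tetrahedron \emph{thin} if it lies between two parallel normal disks and its vertical edges miss the sutures. Call a piece of a solid torus between consecutive meridian disks thin if it meets only thin pieces. The number of pieces that are not thin is bounded. The thin pieces form an $I$-bundle, which is attached to the remainder along a bounded number of vertical rectangles. Call a boundary circle of its base \emph{free} if it lies under none of these rectangles.

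Consider the component of $N|S^*$ that contains $T$. Its sutures cross each edge segment at most three times, and none of them bounds a disk in the boundary. So this component, with the untouched cores drilled out, is determined by a bounded amount of data together with the following information: the topological types of the bases $\Sigma$ of boundedly many $I$-bundles, and the sutures over their free circles.

Suppose that the horizontal boundary of such a bundle $B$ lies entirely in $R_+$. Replace $R_+\cap\partial B$ by $\partial B\smallsetminus R_+$. This gives a surface homologous to $R_+$, with boundedly many spheres and disks. Its Euler characteristic is $\chi(R_+)-2\chi(\Sigma)$, up to a bounded error. Since $R_+$ is norm-minimizing, $|\chi(\Sigma)|$ is bounded. The same argument applies to $R_-$.

Any other bundle is a product $\Sigma\times I$ running from $R_-$ to $R_+$, with one suture over each free circle. If $\Sigma$ is planar and has no free circle, it has bounded complexity. Otherwise $\Sigma$ lies in no disk of $R_\pm$. Consider the product annuli over curves parallel to its non-free circles. Each compressible one cuts off a product ball on the side away from $\Sigma$. Decomposing along the others removes $\Sigma\times I$, apart from collars, from the component containing $T$. What remains is built from boundedly many cells, and $\mathcal L$ is the list of all such manifolds.
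\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
Write $T=T_i$ and $E=E_i$. Let $V$ be the root of $C$, with $E$ removed if it is a solid torus. Then $V$ is hyperbolic.

A \emph{stage} is a connected taut sutured manifold $N\subset V$, together with a set of marked cores lying in $N$. We require that the toroidal sutures of $N$ be $T$ and some of the tori bounding children of $C$. We also require that the manifold $\widehat N\subset S^3$, obtained by gluing back the corresponding $E_j$, have connected boundary and at least one suture. Let $N^\circ$ be $N$ with the marked cores drilled out, the new tori being sutures. The cores are geodesics, so none lies in a ball. Hence $N^\circ$ is taut, and its incompressible product annuli stay incompressible in $N$.

The first stage is $V$, with two meridional sutures on $T_0$ and all its cores marked. Here $N^\circ=M$. Given a stage, we choose a surface $S$ by the first rule that applies.
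\begin{enumerate}
\item If $N^\circ$ is not reduced, take a family of incompressible product annuli that reduces it.
\item If $N^\circ$ has a horizontal surface that misses the toroidal sutures and is not parallel to $R_\pm$, take that surface.
\item If some nonzero $u\in H^1(\widehat N;\Z)$ vanishes on $T$, apply (S1) to $u|_N$ and take a component that is homologically nontrivial in $(\widehat N,\partial\widehat N)$ after capping in the $E_j$. This component misses $T$.
\end{enumerate}
Now apply Lemma \ref{guts}, using no filling in cases (1) and (2). The resulting component containing $T$ is the next stage. The marked cores in it are those that missed $S^*$.

\emph{The number $\rk\widehat N$ does not increase.} In case (3), $S$ meets each torus $T_j$ in parallel copies of $a_j$. Cap these with minimal genus Seifert surfaces in $E_j$ to obtain a nice surface in $\widehat N$. After decomposing along it, the pieces of those $T_j$ that met $S$ are incompressible product annuli, and we decompose along them too. In all three cases the discarded components are taut and balanced. The assertion follows from (S2) and (S4).

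\emph{The number of stages is computably bounded.} The number of toroidal sutures of $N^\circ$ never increases. Consider a run of stages during which it is constant. At the start of the run, glue a figure-eight exterior to each toroidal suture of $N^\circ$, obtaining a taut manifold $N^\flat$. We have $H_2(N^\flat)=0$ if the longitudes are sent to linearly independent classes in $H_1(N^\circ;\Q)$. The classes $a_j$ are independent. By multilinearity, we can therefore achieve independence by sending each longitude to one of two fixed basis curves. So an upper bound for $\rk N^\flat$ can be computed from $N^\circ$. Keep these exteriors in place throughout the run.

An incompressible product annulus in $N^\flat$ can be isotoped off the figure-eight exteriors. So can a horizontal surface: it meets them in null-homologous surfaces, and these consist of annuli because it is norm-minimizing. Case (1) does not increase $\rk N^\flat$, and it does not occur twice in succession. Case (2) decreases $\rk N^\flat$, by (S2). In case (3), $N^\flat$ is reduced and horizontally prime, and $S^*$ misses all the toroidal sutures of $N^\circ$. Undoing the boundary compressions and deletions inside a collar gives a surface in $N^\circ$ with the same boundary as $S$. This surface is nice and homologically nontrivial, so $\rk N^\flat$ decreases by (S3). The run therefore has at most $2\rk N^\flat+1$ steps.

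\emph{The last stage.} When no rule applies, $H^1(\widehat N)$ injects into $H^1(E)=\Z$. So $\partial\widehat N$ is a sphere or a torus. It separates $T$ from $T_0$ in the hyperbolic manifold $V$, so it is a torus parallel to one of them. It is not parallel to $T_0$, because $w_i=0$ would then make rule (3) apply. Thus $N=T\times I$, and it contains no core. Since $N$ is taut and horizontally prime, it has exactly two annular sutures, of some slope $\beta$. Then $\rk(E,\varphi_i^{-1}\beta)=\rk\widehat N\le d(C)$.

It remains to compute the possible $\beta$. The first stage has $N^\circ=M$, and its sutures depend on $\mu$. This dependence disappears at once: the first surface is a Seifert surface, and decomposing along it gives the same result as if $T_0$ were a toroidal suture. So for the first step we apply Lemma \ref{guts} to $M$ with all its boundary toroidal. Iterating the lemma for the computed number of steps then gives a finite list containing every last stage. We read off $\beta$ from the homology class of a suture.
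\end{proof}

\subsection{The JSJ tree}

We use the immersed multicurve of a knot $C$ \cite{HRW1,HRW2}. It lies in a cylinder whose punctures are arranged along one vertical line. The number $\rk(X_C,\beta)$ is its minimal intersection number with the arcs of slope $\beta$ joining the punctures, where local systems are counted with their dimensions. The vertical line cuts the multicurve into $d(C)$ arcs. Exactly one of these goes around the cylinder, because $\widehat{HF}(S^3)$ has dimension one. So on each side of the line there are $(d(C)-1)/2$ \emph{returning arcs}, and each cuts off at least one puncture.

\begin{lemma}\label{curves}
For every slope $\beta$, we have $d(C)\le\rk(X_C,\beta)+1$. If $C'$ is the $(p,q)$-cable of $C$, with $p\ge2$, then $d(C')\ge p\,(d(C)-1)$ and $d(C')\ge|q|$.
\end{lemma}

\begin{proof}
Take all curves and arcs to be geodesics in a hyperbolic metric, so that they intersect minimally. If $\beta\ne\mu$, each returning arc meets the $\beta$-arc that leaves one of the punctures it cuts off. This gives the first inequality.

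By Hanselman and Watson \cite{HaW}, the multicurve of $C'$ is obtained as follows. Place $p$ rescaled and shifted copies of the multicurve of $C$ side by side, join them, and slide the $p$ columns of punctures horizontally onto one line. Before the sliding, that line is a zigzag through all the punctures in order of height. Each puncture has two edges of the zigzag, and both lead to other columns. Whether these edges go left or right depends only on the column. A returning arc meets every edge that leaves, on its side, a puncture which it cuts off. Each column thus contributes at least $d(C)-1$ intersections.

Finally, let $\zeta$ be a $p$th root of unity that maximizes $|\zeta-1|$. The cabling formula gives $|\Delta_{C'}(\zeta)|=|q|\,|\zeta-1|/|\zeta^q-1|\ge|q|$.
\end{proof}

\begin{proposition}\label{tree}
From $K$ one can compute a number $D$ such that, for every $J\le K$, the JSJ tree of $J$ has height at most $D$, and every companion $C$ of $J$ has $d(C)\le D$.
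\end{proposition}

\begin{proof}
By Theorem \ref{volume}, we can compute a bound $h$ for the number of hyperbolic pieces. Let $C'$ be a child of $C$. If the root of $C$ is a cable space or a composing space, then $d(C')<d(C)$, by Lemma \ref{curves} or by multiplicativity.

Suppose that the root is hyperbolic. If the winding number of $C'$ is nonzero, then $d(C')\le d(C)$ by \cite[Corollary 1.5]{BHS}. If it is zero, apply Proposition \ref{avoid} to the template with no solid tori. Together with Lemma \ref{curves}, this gives $d(C')\le d(C)+1$. By \eqref{rank}, we may take $D=d(K)+2h$.
\end{proof}

\subsection{Nonzero winding numbers}

\begin{lemma}\label{sparse}
Fix a template, a nonempty set $I\subset\{1,\dots,r\}$, and the maps $\varphi_j$ for $j\notin I$. One can compute finitely many triples $(i,v,m)$, with $i\in I$, $0\ne v\in H_1(T_i)$ and $m\ge1$, such that every admissible gluing extending these maps satisfies $|a_i\cdot v|\le m$ for one of the triples.
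\end{lemma}

\begin{proof}
Propositions \ref{avoid} and \ref{tree} handle gluings in which $w_i=0$ for some $i\in I$. So suppose that all these $w_i$ are nonzero. Let $M'=M\cup\bigcup_{j\notin I}E_j$. It embeds in $S^3$, so $H=H_1(M')$ is free abelian of rank $|I|+1\ge2$. Let $u\colon H\to H_1(X_C)=\Z$ be induced by inclusion. Multiplicativity of Reidemeister torsion \cite{Tu} gives, for a suitable normalization of $\Delta_C$,
\begin{equation}\label{torres}
\Delta_C(t)\prod_{j\in I}(1-t^{w_j})=(1-t^{u(\mu)})\,u_*(\Delta_{M'})\prod_{j\in I}\Delta_{E_j}(t^{w_j}).
\end{equation}

Write $\Delta_C$ as a sum of at most $D$ signed monomials. Enlarge $H$ by adding a free generator for the exponent of each monomial, and a free generator $\omega_j$ for each $w_j$. Extend $u$ in the evident way. When \eqref{torres} is expanded, its monomials cancel in pairs. Impose the corresponding relations between exponents, obtaining an abelian group $A$. Then \eqref{torres} holds in $\Z[A]$, and $u$ factors through $A$. The possibilities for $\mu$, the signs, the pairing, and the index $i\in I$ maximizing $|w_i|$ form a computable finite set. Fix one of them.

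Let $\bar A$ be the quotient of $A/H_1(T_i)$ by its torsion. We claim that $\mu$ or some $\omega_j$ dies in $\bar A$. Suppose not. The ring $\Z[\bar A]$ is a domain and $\Delta_C(1)=\pm1$, so the left side of \eqref{torres} has nonzero image in it. On the other hand, take coefficients in the fraction field of $\Z[\bar A]$. Then $T_i$ has nonzero homology, so by duality $M'$ is not acyclic. Since $H\to\bar A$ is nontrivial, the image of $\Delta_{M'}$ is the corresponding torsion of $M'$ \cite{Tu}, which is zero. This contradiction proves the claim.

We can therefore compute $m\ge1$ and $v\in H_1(T_i)$ such that $v=m\mu$ or $v=m\omega_j$ in $A$. Now $|u(v)|=|w_i|\,|a_i\cdot v|$, and this equals $m$ or $m|w_j|$. So $v\ne0$, and $|a_i\cdot v|\le m$ by the choice of $i$.
\end{proof}

\section{Bounding the twisting}\label{twist}

For a closed oriented $3$-manifold $Y$ and a homomorphism $\psi\colon\pi_1Y\to G$, let $\rho(Y,\psi)$ be the Cheeger--Gromov invariant. It does not change when $G$ is enlarged. If $Y$ bounds a $4$-manifold over $G$, then $\rho$ is the $L^2$-signature of that manifold minus its ordinary signature. Cha \cite{Ch} proved that if $Y$ has a triangulation with $n$ tetrahedra, then
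\begin{equation}\label{cha}
|\rho(Y,\psi)|\le363090\,n\quad\text{for all }\psi.
\end{equation}

Let $Z$ be the product of a circle with a once-punctured torus. For a knot $J$ put $Y_J=X_J\cup Z$, using a fixed identification of the meridian and longitude with curves on $\partial Z$.

\begin{lemma}\label{rhobound}
From $K$ one can compute a bound for $|\rho(Y_J,\psi)|$, valid for all $J\le K$ and all homomorphisms $\psi$ to sofic groups.
\end{lemma}

\begin{proof}
Let $W'=W\cup(Z\times I)$. Its fundamental group is obtained from $\pi_1Y_J$ by adjoining a solution of a nonsingular system of equations. Over a sofic group, such a system is solvable in an overgroup; this is Pestov's extension \cite{Pe} of the theorem of Gerstenhaber and Rothaus. So after enlarging the target, $\psi$ extends over $W'$.

The ordinary signature of $W'$ is zero. Its $L^2$-signature is at most, in absolute value,
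\[
b_2^{(2)}(W',Y_J)=b_1^{(2)}(W',Y_J)\le b_1^{(2)}(W')+1.
\]
Since $\pi_1Y_K$ surjects onto $\pi_1W'$, the number of its generators bounds $b_1^{(2)}(W')$. Now apply \eqref{cha} to $Y_K$.
\end{proof}

\begin{lemma}\label{tripod}
Let $X_1,X_2,X_3$ have a common boundary $\Sigma$ consisting of $n$ tori, and give them compatible maps to $BG$. Put $Y_{jk}=X_j\cup-X_k$. Then $|\rho(Y_{12})+\rho(Y_{23})+\rho(Y_{31})|\le8n$.
\end{lemma}

\begin{proof}
The three closed manifolds bound a thickening of $X_1\cup X_2\cup X_3$. Classes in $H_2(X_j)$ lie in the radical of its intersection form. By Mayer--Vietoris, the quotient by these classes embeds in $H_1(\Sigma)^2$. So both signatures are at most $4n$ in absolute value.
\end{proof}

\begin{lemma}\label{dehn}
Suppose a torus $T\subset Y$ has finite image $A$ under $\psi$, and a slope $s$ on $T$ has order $q$ in $A$. Let $k$ be a multiple of $|A|$. Let $Y'$ be obtained by regluing along $T$ by the power $\tau_s^k$ of the Dehn twist about $s$. Then $\psi$ induces a homomorphism on $\pi_1Y'$, and
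\[
\rho(Y',\psi)-\rho(Y,\psi)=\pm\frac k3\Bigl(1-\frac1{q^2}\Bigr)+O(1).
\]
The error is bounded by an absolute constant, and the sign is independent of $\psi$.
\end{lemma}

\begin{proof}
The twist acts trivially on $A$. Apply Lemma \ref{tripod} to $Y$ cut along $T$ and to the two mapping cylinders. Up to a bounded error, the left side is the $\rho$-invariant over $A$ of the mapping torus of $\tau_s^k$. This is a circle bundle over a torus, with fiber $s$ and Euler number $\pm k$.

Its $\rho$-invariant is the average of the Atiyah--Patodi--Singer invariants of the characters of $A$. Consider a character with $s\mapsto e^{2\pi i\theta}$, where $0\le\theta<1$. The $G$-signature theorem, applied to the cover of the disk bundle branched along the zero section, gives $\pm2k\theta(1-\theta)+O(1)$; see \cite{CG}. The average of $2\theta(1-\theta)$ over $\theta=0,\frac1q,\dots,\frac{q-1}q$ is $\frac13(1-q^{-2})$.
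\end{proof}

\begin{proposition}\label{twisting}
Given a template, an index $i\ge1$, a nonzero $v\in H_1(T_i)$ and a number $m$, one can compute a finite set containing $\varphi_i$ for every admissible gluing with $|a_i\cdot v|\le m$.
\end{proposition}

\begin{proof}
In this proof, all implied constants are computable from $K$ and the given data.

An admissible gluing embeds $M\cup E_i$ in $Y_J$ for some $J\le K$. Let $O_j$, for $j\ne i$, be the complementary component bounded by $T_j$. The kernel $\Lambda_j$ of $P_j\to\pi_1O_j$ is $\langle a_j\rangle$ if $O_j$ is a solid torus, and is zero otherwise. In either case it is disjoint from $F(M)$.

Call $\Lambda\subset P_i$ \emph{allowed} if it is disjoint from $F(M)$ and is the kernel of the map from $P_i$ to a finite quotient of $\pi_1E_i$. Given such a $\Lambda$, take the group provided by Lemma \ref{long}. Amalgamate it with this finite quotient and with the groups $\pi_1O_j$, along the images of the tori. The vertex groups are residually finite and the edge groups are abelian, so the result is sofic \cite{CD}. We obtain a homomorphism $\psi_\Lambda$ from $\pi_1Y_J$ to a sofic group, which is injective on each $\pi_1O_j$.

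Let $Y(\varphi_i)$ be obtained from $M\cup E_i$ by gluing a copy of $Z$ to each boundary torus in a fixed way. We extend $\psi_\Lambda$ over these copies as follows. Put $A_j=P_j/\Lambda_j$. Let $A_j^+$ be the product of $A_j$ with the integral Heisenberg group, modulo the relation that identifies the generator of the center with the boundary of the punctured torus. Then $A_j\subset A_j^+$, and $P_j\to A_j$ extends to $\pi_1Z\to A_j^+$. Amalgamate the target of $\psi_\Lambda$ with the groups $A_j^+$.

The resulting homomorphism on $O_j\cup-Z$ takes values in the subgroup $\pi_1O_j*_{A_j}A_j^+$. So its $\rho$-invariant does not depend on $\Lambda$. Lemmas \ref{tripod} and \ref{rhobound} now give
\begin{equation}\label{compare}
\rho(Y(\varphi_i),\psi_\Lambda)-\rho(Y(\varphi_i),\psi_{\Lambda'})=O(1)\qquad\text{for all allowed }\Lambda,\Lambda'.
\end{equation}
Let $\beta$ be the slope of $v$.

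\smallskip\noindent\emph{Case 1: $E_i$ is a solid torus.} Either $a_i=\pm\beta$, or $a_i=\tau_\beta^k(a)$ for one of finitely many classes $a$ with $a\cdot\beta\ne0$. We bound $|k|$. Beyond a computable threshold, the integer
\[
(a_i\cdot\beta)\prod_{f\in F(M)\cap P_i}(a_i\cdot f)
\]
is nonzero. It is bounded by a polynomial in $|k|$, so there are primes $q<q'=O(\log^2|k|)$ that do not divide it. The subgroups $\langle a_i\rangle+qP_i$ and $\langle a_i\rangle+q'P_i$ are then allowed, and $\beta$ has order $q$ and $q'$ in the two quotients.

Write $k=k_0+k_1$, with $0\le k_0<qq'$ and $qq'\mid k_1$. The manifold with parameter $k_0$ has a triangulation with $O(qq')$ tetrahedra. Apply \eqref{cha} to it, and Lemma \ref{dehn} to the remaining $k_1$ twists. Then \eqref{compare} gives
\[
|k_1|\,(q^{-2}-q'^{-2})=O(qq').
\]
Hence $|k|=O(\log^{10}|k|)$, which bounds $|k|$.

\smallskip\noindent\emph{Case 2: $E_i$ is a nontrivial knot exterior.} Write $\lambda=\lambda_i$. Then $\varphi_i=\varphi\circ\tau_b^k\circ\tau_\lambda^l$ for one of finitely many maps $\varphi$, where $b=\varphi^{-1}\beta$. If $b=\pm\lambda$, we take $k=0$.

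The finite quotients of $\pi_1E_i$ induce the full profinite topology on $P=\pi_1\partial E_i$ \cite{Ha}. So by searching we can find finite quotients whose kernels on $P$ satisfy $\Lambda\subset nP$ and $\Lambda''\subset2\Lambda$. Here $n$ is so large that no element of $F(M)$ is divisible by $n$. If $b\ne\pm\lambda$, choose a prime $q$ dividing neither $[P:\Lambda]$ nor $b\cdot\lambda$. Let $\Lambda'$ be the intersection of $\Lambda$ with the kernel of $P\to H_1(E_i;\Z/q)$. These subgroups are allowed for every $\varphi_i$.

After enlarging the finite set of maps $\varphi$, we may assume that $k$ and $l$ are divisible by the indices of these subgroups. This changes $b$, but not $b\cdot\lambda$. Apply \eqref{cha} to $Y(\varphi)$, and Lemma \ref{dehn} to both twists. Passing from $\Lambda$ to $\Lambda'$ changes the order of $b$ and preserves that of $\lambda$. So \eqref{compare} bounds $k$. Passing from $\Lambda$ to $\Lambda''$ changes the order of $\lambda$, so \eqref{compare} then bounds $l$.
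\end{proof}

\begin{remark}
A recent preprint \cite{OA} solves nonsingular systems over arbitrary groups. With that result, soficity is not needed in this section, and Lemma \ref{long} could be replaced by the $2\pi$ condition alone. We do not rely on it.
\end{remark}

\section{Proof of the main theorem}\label{final}

\begin{lemma}\label{gluings}
Given $K$ and a template, one can compute a finite set containing all admissible gluings.
\end{lemma}

\begin{proof}
Suppose that the maps $\varphi_j$ have been chosen for $j\notin I$, where $I$ is nonempty. Lemma \ref{sparse} gives finitely many cases. In each case, Proposition \ref{twisting} leaves finitely many choices for one further map $\varphi_i$. Start with $I=\{1,\dots,r\}$, and repeat this $r$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the theorem of J{\o}rgensen and Thurston \cite{KR}, there is a universal constant $\kappa$ with the following property. Every finite volume hyperbolic $3$-manifold $V$ contains a link of closed geodesics whose exterior has a triangulation with at most $\kappa\vol(V)$ tetrahedra. Hyperbolicity is decidable \cite{Ku}. So by Theorem \ref{volume}, we can compute a finite list $\mathcal M$ of hyperbolic manifolds that contains such an exterior for every hyperbolic piece of every predecessor of $K$.

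Enlarge $\mathcal M$ as follows. Whenever $M\in\mathcal M$ and a slope has a multiple in $F(M)$, add the filling of $M$ along that slope, provided it is hyperbolic. This process stops, because the number of cusps decreases. Now every hyperbolic piece of a predecessor is a filling of some $M\in\mathcal M$, with geodesic cores, along slopes that have no multiple in $F(M)$.

We construct finite lists $\mathcal K_n$ of knots, closed under mirroring and reversal. The list $\mathcal K_n$ will contain every companion of a predecessor whose JSJ tree has at most $n$ levels. Let $\mathcal K_0$ be empty, and let $D$ be as in Proposition \ref{tree}. Given $\mathcal K_{n}$, let $\mathcal K_{n+1}$ consist of $\mathcal K_n$ and the following knots, with their mirrors and reverses:
\begin{itemize}
\item the $(p,q)$-torus knots, and the $(p,q)$-cables of members of $\mathcal K_n$, with $|p|,|q|\le D$;
\item the connected sums of at most $D$ members of $\mathcal K_n$;
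\item the nontrivial knots whose exteriors arise from Lemma \ref{gluings}, applied to templates with $M\in\mathcal M$ and with each $E_i$ a solid torus or the exterior of a member of $\mathcal K_n$.
\end{itemize}
In the last item, we can decide whether a manifold is a knot exterior \cite{JS}, and then find a diagram by searching. The exterior determines the knot up to mirroring and reversal \cite{GoL}.

The first item covers torus knot exteriors and cable spaces, by Lemma \ref{curves}. The second covers composing spaces, by the multiplicativity of $d$. The third covers hyperbolic roots. By Proposition \ref{tree}, every predecessor of $K$ is either the unknot or a member of $\mathcal K_{D+1}$.

To obtain $f(c)$, run this algorithm on all diagrams with at most $c$ crossings, and take the largest number of crossings in the output.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The relation $\le$ is transitive. So every member of a chain below $K$ appears on the list given by Theorem \ref{main}.
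\end{proof}

\end{document}
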